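\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\frakb}{\mathfrak b}
\newcommand{\GL}{\mathrm{GL}_2^+(\mathbb R)}

\begin{document}
\title{Irreducibility of Gothic Teichm\"uller curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
M\"oller and Torres-Teigell decomposed the Gothic curve $G_D$ of non-square discriminant into subcurves $G_D(\frakb)$ and computed their Euler characteristics. We prove that these subcurves are irreducible for every $D$, as they expected. This classifies the primitive Gothic Teichm\"uller curves and gives the Euler characteristic of each of them. We also classify the arithmetic Gothic Teichm\"uller curves.
\end{abstract}

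\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Gothic locus $\Omega G\subset\Omega\mathcal M_4(2,2,2)$ of McMullen, Mukamel and Wright \cite{MMW} is a four-dimensional $\GL$-orbit closure. Each of its surfaces has a two-dimensional Prym variety with a polarization of type $(1,6)$. The eigenforms for real multiplication by the quadratic order $\mathcal O_D$ on this variety generate a finite union $G_D$ of Teichm\"uller curves. For the analogous series in genus two and in the Prym loci, the components were determined by McMullen \cite{McM} and by Lanneau and Nguyen \cite{LN1,LN2}.

For non-square $D$, M\"oller and Torres-Teigell \cite[Theorem~1.1]{MT} wrote $G_D$ as a union of non-empty subcurves $G_D(\frakb)$, one for each ideal $\frakb\subset\mathcal O_D$ of norm~$6$. They expressed $\chi(G_D(\frakb))$ in terms of the Hilbert modular surface $X_D(\frakb)$ and its locus $\mathrm{Red}_{23}(\frakb)$ of $(2,3)$-polarized products. They expected $G_D(\frakb)$ to be irreducible but left this open, so their formula computes a sum over an unknown number of Teichm\"uller curves. We show that the sum always has one term.

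\begin{theorem}\label{thm:main}
For every non-square discriminant $D$ and every ideal $\frakb\subset\mathcal O_D$ of norm $6$, the curve $G_D(\frakb)$ is irreducible. Hence $G_D$ consists of exactly one Teichm\"uller curve if $D\equiv0,12$, two if $D\equiv4,9,16$, and four if $D\equiv1\pmod{24}$. Each of these Teichm\"uller curves $C$ satisfies
\[
-\chi(C)=\tfrac32\,\chi(X_D(\frakb))+2\,\chi(\mathrm{Red}_{23}(\frakb)).
\]
\end{theorem}

The right-hand side is evaluated in \cite[Theorem~11.1]{MT}. It also follows that the formula $\lambda_P=1+\chi(X_D(\frakb))/\chi(C)$ for the Prym Lyapunov exponent, obtained there as an average over components, holds for each curve.

The ideals of norm $6$ are $\langle6,(\sqrt D-r)/2\rangle$, where $r\in\Z/12$ and $r^2\equiv D\pmod{24}$. The invariants $(D,r)$ make sense for square $D$ too, and then they describe the arithmetic Gothic curves.

\begin{theorem}\label{thm:square}
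Let $D$ be a square and $r^2\equiv D\pmod{24}$. If $D\ge49$, or if $(D,r)$ is $(25,1)$ or $(25,5)$, the Gothic eigenforms with invariants $(D,r)$ generate exactly one Teichm\"uller curve. There are no other Gothic eigenforms of square discriminant $D\ge16$. Any Gothic eigenform with $D\le9$ generates the Ornithorynque curve $y^6=x(x-1)(x-t)$.
\end{theorem}

We now outline the proof, which uses no computer calculation. Call a Gothic surface \emph{split} if it has two disjoint, non-parallel equivalence classes of cylinders. Section~\ref{sec:models} constructs three flat models of split surfaces and moves between them. Section~\ref{sec:degen} shows that there are no other models. For eigenforms the models are encoded by integer prototypes (Section~\ref{sec:proto}). In Section~\ref{sec:trans} we find transverse cylinders which show that every eigenform of non-square discriminant $D\neq12,24$ is split. Section~\ref{sec:connect} connects all prototypes with given invariants, and Section~\ref{sec:square} treats the additional cusps that occur for square $D$.

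Prototypes and moves follow the pattern of McMullen's splitting prototypes and butterfly moves \cite{McM}. Passing from an unfavourable cylinder diagram to a transverse one is a method of \cite{LN1,LN2}. The equation used in Section~\ref{sec:degen} is a coordinate form of the description by polar conics in \cite{MMW}, and its dihedral symmetry underlies \cite{EMMW}. The principal boundary of $\Omega G$, which has four types, was determined by Chen, Goujard and M\"oller \cite{CGM}; here we need pairs of cylinder classes. Square-tiled Gothic surfaces were counted asymptotically in \cite{TT}.

\section{Eigenforms and cylinders in the Gothic locus}\label{sec:prelim}

\subsection{The invariants of an eigenform}
A form $(X,\omega)\in\Omega\mathcal M_4(2,2,2)$ is \emph{Gothic} if it has the following two structures, which we regard as part of the data. The first is an involution $J$ with $J^*\omega=-\omega$ and six fixed points, among them the zeros of $\omega$. The second is a degree three map to a genus one curve $B$ that intertwines $J$ with an involution of $B$ and sends the zeros to one point.

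Let $H$ be the quotient of $H_1(X,\Z)$ by the classes that come rationally from $A=X/J$ and $B$. It is the period lattice of the dual Prym variety and carries a polarization $E$ of type $(1,6)$ \cite[Section~3]{MT}. By \cite{MMW}, the locus $\Omega G$ is closed and $\GL$-invariant, $\mathrm{Hom}(H,\C)$ provides local coordinates, and eigenforms are Veech surfaces. We use the same letter for an element of $H$ and for its period, and write $w\times w'=\mathrm{Im}(\bar ww')$.

\begin{lemma}\label{lem:inv}
A Gothic form is an eigenform if and only if, after rescaling, the alternating form $\times$ on $H$ equals $F+\lambda E$, with $\lambda\in\R$ and with $F$ integral and primitive modulo $\Z E$. The area is then $\sqrt D=r+12\lambda$ with $r\in\Z$, and $\frakb=\langle6,(\sqrt D-r)/2\rangle$.
\end{lemma}

\begin{proof}
Choose a symplectic basis with $E(h_1,h_2)=1$ and $E(h_3,h_4)=6$. The area is $6\,h_1\times h_2+h_3\times h_4$. Modulo scalars, the self-adjoint endomorphisms $T$ of $H$ are given by $E(T\cdot,\cdot)=6F$, with $F$ integral and alternating and $F(h_1,h_2)=0$. The order $\Z[T]$ is proper exactly when $F$ is primitive. The form $\omega$ is an eigenform for $T$ exactly when $\times$ is proportional to some $F+\lambda E$.

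In that case put $r=F(h_3,h_4)$. The eigenvalue of $T$ on $\ker\omega$ is $-6\lambda$. Since $T$ has trace $2r$, its eigenvalue on $\omega$ is $r+6\lambda$. The difference $r+12\lambda$ is both $\sqrt D$ and the area. Finally, $\frakb$ is the annihilator of $H^\vee/H=\langle h_3/6,h_4/6\rangle$, on which $T$ acts as $r$.
\end{proof}

We always scale eigenforms in this way. For square $D$ we take the lemma as the definition of $(D,r)$. For non-square $D$ the period map is injective on $H$, so $(D,r)$ depends only on the flat surface.

\subsection{Cylinder classes}
Two cylinders belong to the same \emph{class} if their core curves are multiples of the same primitive vector $w\in H$. The class has \emph{type} $d$ if $E(w,H)=d\Z$. Wright's cylinder deformation theorem \cite{Wr} says that simultaneously shearing and stretching all cylinders of a class preserves $\Omega G$. A tangent vector to $\Omega G$ that only deforms cylinders of the class must be a multiple of $E(w,\cdot)$; compare \cite[Theorem~1.5]{MW}. This has three consequences.
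\begin{itemize}
\item Along a path in $\Omega G$ on which the cylinders of a class persist, they remain a full class, with constant ratios of heights.
\item A direction has at most two classes. Indeed, their deformations are linearly independent, and their primitive vectors span an isotropic subspace.
\item If a class fills the surface, then $w\times\cdot$ is proportional to $E(w,\cdot)$. For an eigenform this forces $D$ to be a square.
\end{itemize}
A cylinder is \emph{simple} if each of its boundaries is a single saddle connection.

\section{Three flat models}\label{sec:models}

The models depend on $u,v,\alpha,\beta\in\C$ with
\begin{equation}\label{eq:pos}
v\times u>0,\qquad\alpha\times u>0,\qquad v\times\beta>0.
\end{equation}
We put $\eta=\alpha+v$ and $\tau=\beta+3u$, and write $\Pi(w,w')$ for the parallelogram with sides $w,w'$. One may picture $v$ as horizontal and $u$ as vertical.

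\subsection{The constructions}
\emph{Model $(1,3)$.} Stack $\Pi(v,u)$, $\Pi(v,\beta/2)$, $\Pi(v,2u)$ and $\Pi(v,\beta/2)$ to form the torus $\C/\langle v,\tau\rangle$. Cut slits with holonomy $u,2u,u$ centred at
\[
z_1=0,\qquad z_2=\tau/2,\qquad z_3=(v+\tau)/2.
\]
The first two slits are the vertical sides of $\Pi(v,u)$ and $\Pi(v,2u)$. Insert a cylinder $\Pi(\alpha/2,u)$ from the left bank of the first slit to the right bank of the third, and another from the left bank of the third to the right bank of the first. Insert a cylinder $\Pi(\alpha,2u)$ between the banks of the second slit.

For $u=i$, $v=1$, $\alpha\in\R$ and $\beta\in i\R$ this is the cathedral of \cite{MMW}, see \cite[Section~2.2]{MT}. The two triangles and two trapezoids of the cathedral assemble to $\Pi(v,2u)$. By $\GL$-invariance and analytic continuation, all surfaces of this model are Gothic.

\emph{Model $(1,6)$.} Perform the same construction with $z_3=v/2$. For small generic $u$, a change of basis of $\langle v,\tau\rangle$ puts the result in model $(1,3)$. So this model is Gothic as well.

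\emph{Model $(2,3)$.} In model $(1,3)$ remove the two cylinders $\Pi(v,\beta/2)$. Then glue the top of $\Pi(v,u)$ to its bottom, and likewise for $\Pi(v,2u)$. The result is the L-shaped genus two surface $Y$ tiled by three copies of $\Pi(\eta,u)$. The two seams have holonomy $v$ and are centred at the Weierstrass points over $\eta/2$ and $u/2$. The other three regular Weierstrass points lie over $(u+\eta)/2$. Thus model $(1,3)$ is $Y$ with two slits, joined crosswise by two cylinders.

The affine group of $Y$ realizes all changes of basis that preserve $u+\eta$ modulo $2$, and it preserves the pair of slit centres. Model $(2,3)$ is the same construction on $Y$, described in a basis $(\eta,u)$ in which the three Weierstrass points lie over $u/2$. It is Gothic, as one sees for small $v$. Now $Y$ is a single cylinder with core $3u$, and the slits are centred at opposite points of the core. They cut it into two cylinders and two copies of $\Pi(v,3u/2)$.

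In each model the cylinders parallel to $u$ and those parallel to $v$ form two disjoint classes, whose types give the model its name. Reading off the closed curves gives $H=\langle u,v,\eta,\tau,\xi\rangle$ with $\xi$ as follows.
\[
\begin{array}{c|c|c|c}
\text{model}&\text{cores of the $u$-class}&\text{cores of the $v$-class}&\xi\\\hline
(1,3)&u,\ u,\ 2u&v,\ v&(\eta+\tau)/2\\
(1,6)&u,\ u,\ 2u&v,\ v\ \text{(homologous)}&\eta/2\\
(2,3)&3u,\ 3u\ \text{(homologous)}&v,\ v&\tau/2
\end{array}
\]
The cylinders of a class have equal moduli, and $J$ exchanges the two of equal size. The $u$-class has area $3\,\alpha\times u$ and its complement has area $v\times\tau$. The $v$-class has area $v\times\beta$ and its complement has area $3\,\eta\times u$. Hence $E(v,\tau)=6$ and $E(\alpha,u)=2$, and these two planes are $E$-orthogonal.

\subsection{Moves}
In model $(2,3)$, each $\Pi(v,3u/2)$ together with the adjacent cylinder is a torus $\C/\langle v,\tau/2\rangle$ slit along $3u/2$. In model $(1,6)$, the complement of the $v$-class consists of two tori $\C/\langle\eta/2,u\rangle$ slit along $v/2$ and a third one of twice the size. Cutting these slit surfaces along another basis gives the following lemma.

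\begin{lemma}\label{lem:moves}
The following changes of parameters do not change the surface, provided that \eqref{eq:pos} holds afterwards. All changes of basis preserve the orientation.

\emph{Left moves} keep $u$ and $\alpha$. In model $(2,3)$ they change the basis $(v,\tau/2)$ arbitrarily. In the other two models they change the basis $(v,\tau)$, where the class of $2(z_3-z_1)$ modulo $2$ has to be $v+\tau$ in model $(1,3)$ and $v$ in model $(1,6)$.

\emph{Right moves} keep $v$ and $\beta$. In model $(1,6)$ they change the basis $(u,\eta/2)$ arbitrarily. In the other two models they change the basis $(u,\eta)$, where the distinguished class of $Y$ modulo $2$ has to be $u+\eta$ in model $(1,3)$ and $u$ in model $(2,3)$.
\end{lemma}

In particular, left moves pass between models $(1,3)$ and $(1,6)$, and right moves pass between models $(1,3)$ and $(2,3)$.

\section{Degenerations of Gothic surfaces}\label{sec:degen}

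The aim of this section is to show that the list of models is complete.

\begin{prop}\label{prop:complete}
Any two disjoint non-parallel classes on a Gothic surface are the $u$-class and the $v$-class of one of the three models.
\end{prop}

\begin{lemma}\label{lem:normal}
The Gothic surfaces are the canonical double covers of
\begin{equation}\label{eq:cubic}
A:\ y^3-3\ell^2y=f,\qquad\omega^2=\frac{m\,(y+2\ell)}{f^2-4\ell^6}\,dx^2.
\end{equation}
Here $\ell,m,f$ are binary forms of degrees $1,1,3$, written in an affine coordinate $x$, such that each of $m(f\pm2\ell^3)$ has four distinct roots.
\end{lemma}

\begin{proof}
The map to $B$ induces a map $x:A\to\mathbb P^1$ of degree three. Let $Z$ and $P$ be the divisors of zeros and poles of $\omega^2$ on $A$. Then $Z$ is the fibre over one branch point of $B\to\mathbb P^1$. The fibres over the other three sum to $P+2Q$, where $Q$ has one point in each of them. So $X\to A$ is obtained by taking the square root of a function with divisor $P+2Q-3Z$, and also of one with divisor $Z-P$. The product of these functions is a square, so $Q\sim Z$.

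The system $|Z|$ embeds $A$ as a cubic $y^3+a(x)y=f(x)$, on which a line $y=-\ell(x)$ cuts out $Q$. Since $x$ ramifies along $Q$, the quadratic form $a+3\ell^2$ has three roots and therefore vanishes. Now $f\mp2\ell^3=(y\pm\ell)^2(y\mp2\ell)$, so $P$ is cut out by $y=2\ell$. As $dx/(y^2-\ell^2)$ is holomorphic, this gives \eqref{eq:cubic}. Conversely, such data define a Gothic surface with $B:w^2=m(f-2\ell^3)$.
\end{proof}

For a generic surface we can take $\ell=1$, $\deg f=3$, and $m$ proportional to $x-x_0$. Let $\Sigma\subset\C$ consist of $x_0$ and the six roots of $f^2-4$. Consider a sequence of generic surfaces with round annuli in $\C\setminus\Sigma$ whose moduli tend to infinity. If the annuli enclose at least two points of $\Sigma$, we call the set of these points a \emph{cluster}. A cluster is \emph{flat} if some lift of the annulus to $X$ has winding number zero with respect to $\omega$.

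\begin{lemma}\label{lem:cluster}
A cluster is flat if and only if, for one choice of sign, it consists of two roots of $f\mp2$, or of all three roots of $f\mp2$ and $x_0$. On such a cluster $f\to\pm2$. The lifts with winding number zero contain closed geodesics, which are asymptotically parallel.
\end{lemma}

\begin{proof}
Centre the annulus at $0$. Suppose that it encloses $n_\pm$ roots of $f\mp2$, and let $\epsilon\in\{0,1\}$ record whether it encloses $x_0$. Near the middle circle, $f\mp2$ is asymptotic to a multiple of $x^{n_\pm}$. These two functions differ by $4$. Hence either $n_+=n_-$ and $f\to\infty$, or $n_\mp=0$ and $f\to\pm2$ for one choice of sign.

On each sheet, $\omega^2$ is asymptotic to a multiple of $x^\mu(dx/x)^2$, and the winding number vanishes exactly when $\mu=0$. In the first case $y\sim f^{1/3}$, so $\mu=2+\epsilon-5n_+/3\ne0$. In the second case $\mu=2+\epsilon-n_\pm$, except on the sheet $y\to-2$, where $\mu=2+\epsilon$. This gives the list. On the sheets with $\mu=0$ the factor $y+2$ tends to $4$, $1$ or $3$, which gives the last claim.
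\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:complete}]
Consider Gothic surfaces with a chosen pair of disjoint non-parallel classes. Call two of them related if they differ by $\GL$ and deformations of the two classes. The sets of mutually related surfaces are open, since $\GL$ moves the two core periods freely and the cylinder deformations supply the other two coordinates. The models are three such sets, distinguished by their types. It suffices to show that there are at most three.

Stretch both classes to infinity, and perturb slightly to get a sequence of generic surfaces. Pass to a subsequence along which $\Sigma\cup\{\infty\}$ converges in $\overline{\mathcal M}_{0,8}$. Each stretched cylinder contains an annulus of large modulus that avoids the preimage of $\Sigma\cup\{\infty\}$. Its core is therefore homotopic to a lift of a short geodesic of $\C\setminus\Sigma$, and this geodesic surrounds a flat cluster. As the two classes are not parallel, there are at least two flat clusters.

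A flat cluster with $n$ roots encloses $n-1$ of the two zeros of $f'$. So we either have a pair of roots of $f-2$ and a pair of roots of $f+2$, or a pair inside a triple. After an affine change of $x$, we are in one of the three cases
\[
\text{(a)}\quad f=x^3-3x+s+tx,\qquad\qquad
(\mathrm b_\pm)\quad f=\pm2+t(x^2-s)(x-1),
\]
with $(s,t)\to0$. Taking residues shows that the squared ratio of the core periods is asymptotic to a positive multiple of $(x_0+1)/(x_0-1)$ in case (a), and of $x_0$ in case $(\mathrm b_\pm)$. Hence $x_0$ converges to a point of the connected set $U$ on which this quantity does not lie in $[0,\infty]$.

In each case take a thin connected neighbourhood of $\{0\}\times U$ in $(s,t,x_0)$-space. Remove the hypersurface where the conditions of Lemma~\ref{lem:normal} fail. The remaining set $W$ is connected. By Lemma~\ref{lem:cluster}, the two families of cylinders persist along every path in $W$ and stay disjoint and non-parallel. They therefore remain two classes, and all points of $W$ are related. So each of the three cases accounts for at most one set of related surfaces.
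\end{proof}

The three cases thus correspond bijectively to the models. In case (a) the cubic degenerates to a line and a conic, so both classes contain a core that is non-zero in $H_1(A)$. In a class of homologous cylinders, $J$ negates the homology class of the cores, so these vanish in $H_1(A)$. Hence (a) is model $(1,3)$. In this case the residues give, more precisely,
\begin{equation}\label{eq:ratio}
(u/v)^2\longrightarrow\frac{x_0+1}{3(x_0-1)}\qquad\text{as }(s,t)\to0.
\end{equation}

\section{Prototypes}\label{sec:proto}

Fix $D>0$ and an integer $r$ with $r^2\equiv D\pmod{24}$. For $i\in\Z$ put
\[
e_i=r+6i,\qquad x_i=\frac{\sqrt D+e_i}2,\qquad y_i=\frac{\sqrt D-e_i}6,\qquad n_i=x_iy_i=\frac{D-e_i^2}{12}.
\]
Then $n_{i+k}=n_i-ke_i-3k^2$ and $n_i\equiv i(r+1)\pmod2$. Let $I=\{i:|e_i|<\sqrt D\}$. This interval is empty exactly for $D\le9$. It has one element exactly for $D\in\{12,16,24,25,36\}$.

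\subsection{Split eigenforms}
For an eigenform with invariants $(D,r)$ in one of the models, put
\[
k=v\times u,\quad a=v\times\alpha,\quad b=\beta\times u,\quad c=\tau\times\alpha,\quad c'=\beta\times\eta.
\]
By Lemma~\ref{lem:inv} these are integers, and $\alpha\times u=y_i$ for some integer $i$. With $j=i-k$ we get $v\times\tau=x_i$, $\eta\times u=y_j$ and $v\times\beta=x_j$. So \eqref{eq:pos} says that $k>0$ and $i,j\in I$. Bilinearity and the Pl\"ucker relation give
\begin{equation}\label{eq:pl}
c-c'=e_i-3k,\qquad ab-kc=n_i,\qquad ab-kc'=n_j.
\end{equation}
The form $F$ is integral on $H$ and primitive modulo $E$ if and only if $c\equiv i+r$ and $c'\equiv j\pmod2$ (these two are equivalent) and the following conditions hold.
\[
\begin{array}{c|c|c}
\text{model}&\text{modulo }2&\text{primitivity}\\\hline
(1,3)&a\equiv c,\ b\equiv c'&\gcd(k,a,b,\frac{a+c}2,\frac{b+c'}2)=1\\[2pt]
(1,6)&a\equiv c'\equiv0&\gcd(k,\frac a2,b,c,\frac{c'}2)=1\\[2pt]
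(2,3)&b\equiv c\equiv0&\gcd(k,a,\frac b2,\frac c2,c')=1
\end{array}
\]
We call such data a \emph{prototype on $[j,i]$} and write it as $(a,b)_{13}$, $(a,b)_{16}$ or $(a,b)_{23}$. Conversely, a prototype determines the four periods up to $\mathrm{SL}_2(\R)$, and hence an orbit of eigenforms with invariants $(D,r)$. Two prototypes are \emph{equivalent}, written $\sim$, if they determine the same orbit.

Left moves fix $i$ and act on the rows of $\left(\begin{smallmatrix}k&a\\b&c\end{smallmatrix}\right)$. Right moves fix $j$ and act on the columns of $\left(\begin{smallmatrix}k&a\\b&c'\end{smallmatrix}\right)$. They include the \emph{twists} $\alpha\mapsto\alpha+2u$ and $\beta\mapsto\beta+2v$, which add $2k$ to $a$ and to $b$ respectively. The substitution
\[
(r,e_i,e_j,a,b,c,c')\mapsto(5r,-e_j,-e_i,b,a,c',c)
\]
exchanges models $(1,6)$ and $(2,3)$, and it exchanges left and right moves. So every statement proved with moves has a \emph{dual}.

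Let $a^*=a/2$ in model $(1,6)$ and $a^*=a$ otherwise. Let $b^*=b/2$ in model $(2,3)$ and $b^*=b$ otherwise. We will use the following left moves and their duals.
\begin{itemize}
\item[(M1)] With $g=\gcd(k,b^*)$, we can pass to a prototype on $[i-g,i]$. If we start in model $(1,3)$ or $(1,6)$, we can end in model $(1,3)$.
\item[(M2)] In models $(1,3)$ and $(1,6)$, if $k\mid b$, we can replace $a$ by $a-2n_i/k$.
\item[(M3)] We can pass from model $(1,3)$ to model $(1,6)$, replacing $(k,a)$ by $(k+b,a+c)$, if $k+b>0$ and $i-k-b\in I$.
\end{itemize}
For (M1) choose the new $v$ with $v\times u=g$. There are two choices modulo $2$, and at most one of them is the distinguished class. Move (M2) is the square of the transvection along $\tau-(b/k)v$, and (M3) is $v\mapsto v+\tau$.

If $i-1,i\in I$, there is exactly one prototype of model $(1,3)$ on $[i-1,i]$ up to twists. We call it $R_i$. By (M1) and its dual, a prototype on $[j,i]$ is equivalent
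\begin{equation}\label{eq:red}
\text{to $R_i$ if }\gcd(k,b^*)=1,\qquad\text{and to $R_{j+1}$ if }\gcd(k,a^*)=1.
\end{equation}

\subsection{Cusps}
A \emph{two-class cusp} is a periodic direction with two classes on an eigenform. Perturb the periods linearly so that the classes become non-parallel. By Proposition~\ref{prop:complete}, the eigenform is then a limit of surfaces in one of the models, with convergent parameters. Choosing the sign of the perturbation, we may assume that $u=-\rho v$ in the limit, with $\rho>0$.

The cusp is thus described by a prototype with $k=0$, in which $c$ has to be recorded as well. This prototype determines the orbit. Omitting the index $i=j$, we have
\[
a,b>0,\qquad ab=n,\qquad\rho=b/x=y/a.
\]
The models contain saddle connections with holonomy $(v+u)/2$ and $(v+3u)/2$, respectively $v+2u$, respectively $v+3u/2$. Hence
\begin{equation}\label{eq:forbid}
\rho\ne\tfrac13,1\ \text{ in }(1,3),\qquad\rho\ne\tfrac12\ \text{ in }(1,6),\qquad\rho\ne\tfrac23\ \text{ in }(2,3).
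\end{equation}

\begin{lemma}\label{lem:good}
If a two-class cusp has $x>3b^*$ or $y>a^*$, the surface is split. If $x>3$ and $b^*=1$, it lies in the orbit of $R_i$.

Consequently, on an eigenform that is not split, the complement of a class with primitive vector $w$ has area at most $3|w'\times w|$, for every $w'\in H$ with $E(w',w)=0$ and $w'\times w\ne0$.
\end{lemma}

\begin{proof}
If $x>3b^*$, the slits parallel to $u$ remain embedded and disjoint in the limit. So (M1) still applies, and it leads to $[i-b^*,i]\subset I$. If $y>a^*$, the same holds for the slits parallel to $v$. For the last claim, note that $u^\perp\times u=b^*\Z$ and $v^\perp\times v=a^*\Z$, where $\perp$ refers to $E$. The complements of the two classes have areas $x$ and $3y$.
\end{proof}

\begin{lemma}\label{lem:phi}
The cusps of a Gothic Teichm\"uller curve of non-square discriminant are neither all of model $(1,6)$ nor all of model $(2,3)$.
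\end{lemma}

\begin{proof}
The function $\Phi=\mathrm{disc}(f-2\ell^3)/\mathrm{disc}(f+2\ell^3)$ is holomorphic and nowhere zero on $\mathbb P\Omega G$. In case $(\mathrm b_\pm)$, the function $\Phi^{\pm1}$ is comparable to $st^2$. Thus $\Phi$ tends to $0$ in one of the two models and to $\infty$ in the other when both classes are stretched. Along a loop given by positive Dehn twists in both classes, $\Phi$ therefore has non-zero winding number, whose sign depends only on the model. By continuity this remains true for parallel classes, and so for the loop around a cusp. But the winding numbers around all cusps sum to zero.
\end{proof}

\section{Transverse cylinders}\label{sec:trans}

The main result of this section deals with the cusps to which Lemma~\ref{lem:good} does not apply.

\begin{prop}\label{prop:split}
Suppose that an eigenform is not split and has a cusp of model $(1,3)$, or a cusp of model $(1,6)$ with $\rho\ne1/3$. Then $|I|=1$.
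\end{prop}

We will construct cylinders whose core $w$ satisfies $E(w,H)=\Z$. If some element of $w^\perp$ is not parallel to $w$, the direction of $w$ is a two-class cusp of model $(1,3)$ or $(1,6)$. The cylinder is then one of the two small cylinders of the $u$-class, so that class has six times its area. We mark the data of the new cusp with a tilde.

\begin{lemma}\label{lem:cross}
For a prototype of model $(1,3)$ with $k\ge0$, put
\[
p=-\frac{a+c}2,\qquad q=\frac{3b+c'}2,\qquad\hat e=3(k+b-a)-2e_i,\qquad\hat y=\frac{\sqrt D-\hat e}6.
\]
Suppose that $p+q>0$ and $\hat y+\min(0,p,q)>0$. Then the surface has a cusp of model $(1,3)$ or $(1,6)$ with $\tilde y=\hat y+\min(0,p,q)$ and $\tilde b=\gcd(p,q)$. In particular $\tilde e=\hat e$ if $p,q\ge0$.
\end{lemma}

\begin{proof}
Let $k>0$, and place the lower left corner of $\Pi(v,2u)$ at $0$. The third slit runs from $s_1=(v+u)/2$ to $s_2=(v+3u)/2$. Consider the closed strip formed by the triangle $(0,s_1,s_2)$, the adjacent $\Pi(\alpha/2,u)$, the upper left half of $\Pi(v,u)$, the $\Pi(v,\beta/2)$ above it, and the triangle $(0,v,s_1)$. Its holonomy is $w=s_2+(\alpha+\beta)/2=(\eta+\tau)/2$. Modulo $w$, its vertices are
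\[
0,\ s_2,\ s_2+\tfrac\alpha2\ \text{ on the left},\qquad
s_1,\ s_1+\tfrac\alpha2,\ s_2+\tfrac\alpha2+v,\ v\ \text{ on the right}.
\]
We have $\alpha\times w=p$, $\beta\times w=q$, $2s_1\times w=\hat y$ and $v=3s_1-s_2$. So the function $2(\cdot\times w)$ takes the values
\[
0,\ -p-q,\ -q\qquad\text{and}\qquad\hat y,\ \hat y+p,\ 3\hat y+p,\ 3\hat y+p+q
\]
at these vertices. Hence the strip contains a maximal cylinder with core $w$ and area $\frac12(\hat y+\min(0,p,q))$. This computation only involves cross products, so it applies to the approximating surfaces when $k=0$ and passes to the limit. Finally, $E(w,u)=1$ and $w^\perp=\langle w,\alpha,\beta\rangle$.
\end{proof}

\begin{lemma}\label{lem:cross2}
For a cusp of model $(1,6)$ with $\frac13\le\rho<\frac12$, put
\[
z=-(a+c),\quad U=b+\rho a,\quad K=(3\rho-1)(x+a),\quad\hat x=(3\rho-1)(2x+3a).
\]
Suppose that $|z|<U$ and $(z,K)\ne(0,0)$. Then the surface has a cusp of model $(1,3)$ or $(1,6)$ with $\tilde x=\hat x+3\max(0,|z|-K)$ and $\tilde b=\gcd(z,K)$. If $|z|=K$, its model is $(1,3)$.
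\end{lemma}

\begin{proof}
Since $\rho<1/2$, the surface is still the torus with three disjoint slits, now parallel to $v$. Let $w=\eta+\tau$ and $V=v\times w=x+a$. Then $w\times u=U=\rho V$, $\alpha\times w=z$ and $K=3U-V$.

Consider trajectories with holonomy $w$ that start in a gap between the short slits, cross the large cylinder, and return to that gap. In the developed picture, the two boundaries of the large cylinder are centred at $\mp\alpha/2$, and the gap is centred at $-w/2-v/4$. Under $\cdot\times w$ they project to $[-U,U]\mp z/2$ and to $[(U-V)/2,-U/2]$. The intersection of these intervals gives a cylinder of area $\frac12\min(V-2U,U-|z|)$.

We have $E(w,u)=2$, $E(\eta/2,w)=3$ and $w^\perp=\langle w,\alpha,v+3u\rangle$. Moreover $(v+3u)\times w=-K$ and $\hat x=\sqrt D-3(V-2U)$. This gives $\tilde x$ and $\tilde b$. If $|z|=K$, one boundary of the new cylinder contains two different zeros, while $\tilde\rho=K/\hat x<1/2$. In model $(1,6)$ the cylinder would be simple for this ratio.
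\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
\emph{Model $(1,3)$.} By Lemma~\ref{lem:good} and \eqref{eq:forbid} we have $\frac13<\rho<1$. In Lemma~\ref{lem:cross}, put $K=p+q$ and $\hat x=\sqrt D-3\hat y$. Then
\[
K=\tfrac12(3\rho-1)(x+a),\qquad\hat y=\tfrac12(1-\rho)(x+a),\qquad\hat x=\tfrac12(3\rho-1)(x+3a)>K.
\]
Twists preserve these numbers and let $p$ run through a residue class modulo $g=\gcd(a,b)$. Note that $g\le b<K+\hat y$.

Consider a value of $p$ in $(-\hat y,K+\hat y)$. If it has distance $\delta>0$ from $[0,K]$, then $\tilde x=\hat x+3\delta>3\tilde b$, which contradicts Lemma~\ref{lem:good}. So $p\in[0,K]$ and $K<\hat x\le3\gcd(p,K)$. Hence $p\in\{0,K/2,K\}$.

Suppose that $K/2$ is the only such value. Then $\hat x\le3K/2$, which means $x\ge3a$. It follows that $g\ge K/2+\hat y=\frac14(1+\rho)(x+a)>a$, which is absurd. So $0$ or $K$ is a value. The neighbouring value $g$ or $K-g$ also lies in the interval, and hence $g\mid K$. Then $g$ divides $a,b,p,q$, so $g=1$ by primitivity. Now $p=1$ gives $\hat x\le3$, and $p=-1$ gives $\hat y\le1$. Therefore $|I|=1$.

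\emph{Model $(1,6)$.} Here $\frac13<\rho<\frac12$, and we may assume that the surface has no cusp of model $(1,3)$. In Lemma~\ref{lem:cross2} we have $\hat x>2K>0$. The moves $\alpha\mapsto\alpha+2u$ and $\tau\mapsto\tau+v$ let $z$ run through a residue class modulo $2g$, where $g=\gcd(a/2,b)<U$. As before, every value in $(-U,U)$ satisfies $|z|\le K$ and $3\gcd(z,K)>2K$. The values $\pm K$ are excluded, so $0$ is the only one. Hence $2g\ge b+\rho a$, which forces $a=2b$.

The new cusp has $\tilde b=K=b-e$ and $\tilde a=(1-2\rho)(2x+3a)=2b+2e$. Its ratio $K/\hat x$ also lies strictly between $\frac13$ and $\frac12$. So $\tilde a=2\tilde b$ as well, that is, $e=0$. Then $c=c'=-2b$, and primitivity gives $b=1$ and $D=24$.
\end{proof}

\section{Connecting the prototypes}\label{sec:connect}

In this section $D$ may be a square.

\begin{prop}\label{prop:connect}
All split eigenforms with given invariants $(D,r)$ lie in one orbit.
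\end{prop}

We first reduce to the prototypes $R_i$, and then compare these.

\begin{lemma}\label{lem:descent}
A prototype on $[j,i]$ with $j<i$ is equivalent to some $R_l$ with $j<l\le i$, unless $D\equiv20\pmod{32}$. In that case it may instead be equivalent to $S_l=(0,2)_{13}$ on $[l-2,l]$ for some even $l$. On this interval, $S_l\sim(2,2)_{13}\sim(2,0)_{13}$.
\end{lemma}

\begin{proof}
Choose an equivalent prototype on a subinterval with $k>0$ minimal. By (M1) and its dual, we may assume that its model is $(1,3)$ and that $k$ divides $a$ and $b$. By (M2) and its dual, $k$ divides $2c$ and $2c'$. So $k$ is a power of $2$, by primitivity.

Suppose that $k>1$. Then $a,b,c,c'$ are even, and up to duality $a+c\equiv2\pmod4$. Twists preserve this congruence. If $b/k$ were even, we could twist to $b=0$, and (M3) and \eqref{eq:red} would lead to $k=1$. So we can twist to $b=k$. The move $(v,\tau)\mapsto(\tau,2\tau-v)$ then replaces $(a,c)$ by $(c,2c-a)$. Hence $k\mid c$, and so $k=2$.

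Using this move if necessary, we arrange $a\equiv0$ and $c\equiv2\pmod4$. Since $a/k$ is now even, the dual argument shows that $4\mid b+c'$. By \eqref{eq:pl}, $n\equiv4\pmod8$ at both ends of the interval. So $e\equiv2\pmod4$ there, and $D\equiv20\pmod{32}$. The last move and its dual give the stated equivalences.
\end{proof}

\begin{lemma}\label{lem:rel}
Let $[j,j+k]\subset I$. Then $R_{j+1}\sim R_{j+k}$ in each of the following cases.
\begin{itemize}
\item[(a)] $k\in\{2,4\}$, $r$ is even and $j$ is odd.
\item[(b)] $k\in\{2,4\}$, $j$ is even and $n_j\equiv2\pmod4$. If $k=4$ and $r$ is odd, then also $R_{j+1}\sim R_{j+3}$.
\item[(c)] $k=2$, $j$ is even, $n_j\equiv4\pmod8$ and $8\nmid n_{j+2}$.
\item[(d)] $k=3$, and neither $n_j$ nor $n_{j+3}$ is divisible by $9$.
\end{itemize}
\end{lemma}

\begin{proof}
We apply \eqref{eq:red} to prototypes on $[j,j+k]$. For (a) use $(1,n_j+k)_{13}$, and for (b) use $(2,n_j/2)_{16}$. For the second claim in (b), move (M1) takes $(1,n_j)_{13}$ to a prototype of model $(1,3)$ on $[j+2,j+4]$, whose entry $a\equiv r$ is odd.

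For (c) with $r$ odd, we have $n_{j+2}\equiv2\pmod4$. Start from $(0,0)_{16}$. The move $u\mapsto u+\eta/2$ makes $b^*$ odd, while (M2) makes $a^*$ odd. For (c) with $r$ even, start from $(0,0)_{13}$, which has $c\equiv c'\equiv2\pmod4$. Then (M3) makes $a^*$ odd, while its dual makes $b^*$ odd.

For (d) use model $(1,3)$. Apart from their parities and primitivity, the only condition on $a$ and $b$ is $ab\equiv n_j\pmod3$. If $3\nmid n_j$ we are done. Otherwise take $a$ and $b$ divisible by $3$, so that $c$ and $c'$ are not. Then (M2) makes $a$ prime to $3$, while its dual makes $b$ prime to $3$.
\end{proof}

\begin{lemma}\label{lem:cuts}
All $R_i$ are equivalent, except possibly if $(D,r)$ is one of
\[
(105,9),\quad(121,7),\quad(121,11),\quad(132,6),\quad(177,3),\quad(201,9).
\]
\end{lemma}

\begin{proof}
Call $m$ a \emph{cut} if $m\pm1\in I$ and $R_m\not\sim R_{m+1}$. We claim that, up to duality, every cut has the form $m=j+1$ with $j$ even and
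\begin{itemize}
\item $r$ odd, $j-2\notin I$ and $8\mid n_j$, or
\item $r$ even, $j-1\notin I$, $4\mid n_j$, and $8$ divides $n_j$ or $n_{j+2}$.
\end{itemize}
We use the parts of Lemma~\ref{lem:rel}. If $r$ is odd, duality changes the parity of $m$, so we may take $j$ even. Then $8\mid n_j$ by (b) and (c). Hence $n_{j-2}\equiv2\pmod4$, and (b) on $[j-2,j+2]$ shows that $j-2\notin I$. If $r$ is even, (a) shows that $m$ is odd and that $m\pm2$ are not both in $I$. The congruences again follow from (b) and (c).

Thus there is at most one \emph{left cut} of the form above, and at most one dual \emph{right cut}, which is at least $\max I-2$. If $D\equiv20\pmod{32}$ there are no cuts, since $n_j\equiv4\pmod8$ for all even $j$. The list in the lemma is closed under duality, so suppose that $j+1$ is a left cut. Put $N=\max I-j\ge2$. Then $N<y_j\le N+1$ and $x_j\le6$, and $x_j\le3$ if $r$ is even.

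\emph{Case $N\ge7$.} Some $k\le N-2$ does not divide $n_j/2$. Indeed, $n_j/2\le3(N+1)$, which is less than $60$ for $N\le18$ and less than $(N-2)(N-3)$ for $N\ge19$. The prototype $(2,n_j/2)_{16}$ on $[j,j+k]$ is equivalent to $R_{j+1}$. By (M1) and Lemma~\ref{lem:descent}, it is also equivalent to some $R_l$ with $j+2\le l\le\max I-2$. But $R_l\sim R_{j+2}$, a contradiction.

\emph{Case $3\le N\le6$.} We first check that (d) applies to $[j,j+3]$. This is clear if $3\nmid n_j$. Otherwise $n_j=24$ with $r$ odd, or $n_j=12$ with $r$ even.

If $n_j=12$, then $8$ divides $n_{j+2}=-2e_j$, and $e_j=12/y_j-3y_j$ with $4\le y_j\le7$. So $e_j\in\{-12,-16\}$ and $n_{j+3}\in\{21,33\}$. If $n_j=24$ and $3\mid r$, then $n_{j+3}\equiv24\pmod9$. If $n_j=24$ and $3\nmid r$, then $x_j>3$, so $j-1\in I$, and $3\nmid n_{j-1}$. In this last situation (d) gives $R_j\sim R_{j+2}$, which is impossible because $j$ is not a cut.

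Hence $R_{j+1}\sim R_{j+3}$, and $j+2$ must be a right cut. Then $r$ is odd, $N\le4$, and $8$ divides $n_j-n_{j+3}=3(e_j+9)$. Since $-15<e_j<-3$, we get $e_j=-9$ and $D\in\{177,273,369\}$. For $D=273$ and $369$ we have $j+4\in I$, and $(n_{j+1},n_{j+4})$ is $(22,4)$ and $(30,12)$ respectively. Then (d) gives $R_{j+2}\sim R_{j+4}\sim R_{j+3}$, a contradiction. This leaves $(177,3)$.

\emph{Case $N=2$.} Here $e_j=n_j/y_j-3y_j$ with $2<y_j\le3$. For odd $r$, this leaves $(n_j,e_j)=(8,-5)$, $(8,-3)$ and $(16,-3)$. For even $r$ we have $|I|=3$, so by duality we may assume that $8\mid n_j$. This leaves $(8,-6)$. The corresponding invariants are $(121,7)$, $(105,9)$, $(201,9)$ and $(132,6)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:connect}]
If $l-4\in I$, move (M3) takes $S_l$ to a prototype with $k=4$ and $a^*$ odd, so $S_l\sim R_{l-3}$. The dual argument applies if $l+2\in I$. Otherwise $I$ has exactly two even elements. For $D\equiv20\pmod{32}$ this means that $(D,r)$ is $(84,6)$, $(180,6)$, $(276,6)$, $(148,2)$ or $(148,10)$.

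These five cases and the six of Lemma~\ref{lem:cuts} are settled by Table~\ref{tab}. Each row applies Lemma~\ref{lem:cross} to a prototype of model $(1,3)$. When several rows belong to one pair $(D,r)$, each starts from the cusp found in the row before. That cusp has model $(1,3)$ because $a$ or $i$ is odd, and twists give any value of $p$ because $\gcd(a,b)=1$. The rows for $D=81$ are only needed in Section~\ref{sec:square}.

\begin{table}[ht]
\[
\begin{array}{c|r|c|c|c|r}
(D,r)&e_i&k&(a,b)&(p,q)&\hat e\\\hline
(84,6)&6&2&(0,2)&(1,2)&0\\
(180,6)&6&2&(2,2)&(1,1)&-6\\
(276,6)&6&2&(2,4)&(2,3)&0\\
(148,2)&2&2&(0,2)&(3,2)&8\\
(148,10)&10&2&(0,6)&(1,6)&4\\\hline
(105,9)&9&1&(-1,5)&(4,1)&3\\
(177,3)&3&1&(1,5)&(4,3)&9\\
(201,9)&9&1&(1,7)&(1,6)&3\\
(132,6)&6&2&(0,2)&(2,1)&0\\\hline
(121,7)&7&1&(1,5)&(0,5)&1\\
&1&0&(2,5)&(0,6)&7\\
&7&0&(1,6)&(1,4)&1\\\hline
(121,11)&5&1&(2,2)&(1,0)&-7\\
&-7&0&(6,1)&(1,1)&-1\\\hline
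(81,9)&3&1&(0,2)&(3,0)&3\\
&3&0&(2,3)&(1,1)&-3
\end{array}
\]
\caption{Transverse cylinders for small discriminants.}\label{tab}
\end{table}

Write $R(e_i)$ for $R_i$. In each of the eleven cases the last row has $\gcd(p,q)=1$, and by Lemma~\ref{lem:good} it ends in the orbit of $R(\hat e)$. This connects $S_l$ to some $R_i$ in the first five cases.

For $D=105,177,201$, the table gives $R(3)\sim R(9)$, and Lemma~\ref{lem:rel}(d) gives $R(-3)\sim R(9)$. For $D=132$, the prototype in the table is equivalent to $R(6)$ by the dual of (M3), so $R(6)\sim R(0)$. For $D=121$, the table connects the two prototypes $R_i$ directly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $D$ is not a square, every cusp has two classes and an irrational ratio $\rho$. By Lemma~\ref{lem:phi}, every component of $G_D(\frakb)$ has a cusp of model $(1,3)$ or $(1,6)$. If $|I|\ge2$, its surfaces are split by Proposition~\ref{prop:split}, and Proposition~\ref{prop:connect} shows that there is only one component.

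If $D=12$, the only cusp prototype up to twists is $(1,1)_{13}$. If $D=24$, the only ones are $(2,1)_{16}$ and $(1,2)_{23}$, and by Lemma~\ref{lem:phi} every component has both. This proves irreducibility. The number of curves is the number of classes $r\bmod12$ with $r^2\equiv D\pmod{24}$, and their Euler characteristic is given by \cite[Theorem~1.1]{MT}.
\end{proof}

\section{Square discriminants}\label{sec:square}

Three points need attention when $D$ is a square. A class may fill the surface, the ratio $\rho=1/3$ occurs in model $(1,6)$, and Lemma~\ref{lem:phi} is not available.

\begin{lemma}\label{lem:fill}
An eigenform without two-class cusps has $D\le9$ and generates the Ornithorynque curve.
\end{lemma}

\begin{proof}
Every class on such a surface fills it. A class persists on nearby eigenforms of non-square discriminant, so it has one of the shapes listed in Section~\ref{sec:models}. A periodic direction has nine saddle connections.

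Suppose that there is a simple cylinder. A filling class cannot consist of two simple cylinders. The large cylinder of a filling class of type $1$ cannot be simple either, since its top would have to be its bottom. So every simple cylinder is a small cylinder of type $1$, and has $1/6$ of the area. In its direction both small cylinders are simple, so at least five saddle connections lie on both the top and the bottom of the large cylinder. Each of them spans a transverse simple cylinder. The areas of these sum to at most the area of the large cylinder, which is $2/3$ of the total. Since $5/6>2/3$, this is a contradiction.

Hence no saddle connection lies on both sides of one cylinder. In a class of type $1$, the top of the large cylinder would then be glued exactly to the bottoms of the two small ones. A neighbourhood of these saddle connections would have three boundary circles and so odd Euler characteristic, which is impossible for zeros of even order. Thus every periodic direction consists of two homologous cylinders.

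Normalize the period lattice to $\Z^2$, and let $N$ be the area. Then $\sqrt D$ divides $N$ by Lemma~\ref{lem:inv}, and $N\ge3$ because $\omega$ has a double zero. On every surface in the $\mathrm{SL}_2(\Z)$-orbit, the horizontal cylinders have circumference $N$ and total height $1$. By \cite{EKZ}, the sum of the non-negative Lyapunov exponents of a square-tiled surface in this stratum is $\frac23$ plus the orbit average of the sum of the horizontal moduli. So $1\le\lambda_1+\dots+\lambda_4=\frac23+\frac1N$. It follows that $N=3$ and $\lambda_2=\lambda_3=\lambda_4=0$. The only such Teichm\"uller curve in genus four is the Ornithorynque curve \cite{Mo}.
\end{proof}

\begin{lemma}\label{lem:third}
If an eigenform is not split and has a cusp of model $(1,6)$ with $\rho=1/3$, then $D=25$.
\end{lemma}

\begin{proof}
Here $\sqrt D=3b+a$ and $e=3b-a$. Let $w=\tau+\eta/2$, $U=w\times u=b+a/6$ and $z=\alpha\times w=-c-a/2$. Consider trajectories with holonomy $w$ that start in the gap next to the long slit, cross the cylinder from the third slit to the first, and return. Under $\cdot\times w$, the gap projects to $[-U/2,U/2]$, and the two slits project to intervals of length $U$ centred at $(-3U\mp z)/4$. So for $|z|<U$ there is a cylinder of area $(U-|z|)/4$.

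We have $E(w,u)=1$ and $E(w,\alpha)=0$. If $0<|z|<U$, the complement of the new class has area $\frac32(b+a/2+|z|)>3|z|$, contrary to Lemma~\ref{lem:good}. As $z$ runs through a residue class modulo $2g$ with $g=\gcd(a/2,b)$, it takes the value $0$, and $2g\ge U$. Hence $a/b\in\{2,4,6\}$, $c=-a/2$ and $c'=a/2-3b$. By primitivity, $(a,b)$ is $(2,1)$, $(8,2)$ or $(6,1)$.

For $(8,2)$, Lemma~\ref{lem:cross2} gives a cusp with $\tilde b=4$ and $\tilde x=12$. By \eqref{eq:forbid} it has model $(1,6)$, but it is not on our list. The cusp $(6,1)$ is the only one with $(D,r)=(81,9)$, $e=-3$ and $b=1$. By Table~\ref{tab} it lies on a split surface. This leaves $(2,1)$, where $D=25$.
\end{proof}

The next lemma is a geometric counterpart of the duality of prototypes.

\begin{lemma}\label{lem:iota}
The involution $\iota:(\ell,m,f)\mapsto(-\ell,-m,f)$ of $\Omega G$ commutes with $\GL$. It preserves model $(1,3)$ and exchanges the other two, both for split surfaces and for two-class cusps.
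\end{lemma}

\begin{proof}
Take $\ell=1$ and $y=2\cos2\phi$. The six branches of $\omega$ over the $x$-line are $\omega_\nu=\theta\cos(\phi+\nu\pi/3)$, where $\theta^2=4m\,dx^2/(f^2-4)$. The branches of the image form are
\[
\theta\sin(\phi+\nu\pi/3)=(\omega_{\nu-1}-\omega_{\nu+1})/\sqrt3.
\]
Passing to the Galois closure, we see that the new periods are locally constant real linear combinations of the old ones. So $\iota$ commutes with $\GL$.

The map $\iota$ preserves case (a) of Section~\ref{sec:degen}, exchanges the cases $(\mathrm b_\pm)$, and preserves the flat clusters. Consider the affine family of cylinder deformations of a split surface. When both classes are tall, the image lies in the dual model. Its core periods are bounded affine functions on the family, and so they are constant. The image family therefore consists of cylinder deformations too.

Corresponding cylinders cover the same annulus in the $x$-line, so their moduli are asymptotically proportional. Being affine, these moduli satisfy $\tilde\mu=\kappa\mu+\kappa'$, where $\kappa>0$ depends only on the type. A class can be shrunk within $\Omega G$, for all values of its twist, exactly as long as its modulus is positive. Hence $\kappa'=0$. This proves the claim for split surfaces, and the claim for cusps follows by continuity.
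\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
If $D\le9$, then $I$ is empty and Lemma~\ref{lem:fill} applies. Let $D\ge16$, so that every eigenform has a two-class cusp.

For $D=16,25,36$ we have $n=1,2,3$ respectively. Condition \eqref{eq:forbid} leaves only the following cusp prototypes, each unique up to twists:
\[
(1,2)_{13},\ (2,1)_{16}\ \text{ for }(25,1),\qquad(2,1)_{13},\ (1,2)_{23}\ \text{ for }(25,5).
\]
The two of model $(1,3)$ have $\rho=2/3$ and $\rho=1/2$. They exist, because by \eqref{eq:ratio} these ratios occur near $x_0=\pm7$, and heights and twists can be chosen freely. Lemma~\ref{lem:cross} with $p=q=1$ leads from $(1,2)_{13}$ to $(2,1)_{16}$. So there is exactly one curve with invariants $(25,1)$.

Now suppose that some eigenform is not split and that all its two-class cusps have model $(2,3)$. Its image under $\iota$ is a Gothic Veech surface, hence an eigenform. The image is not split, and all its two-class cusps have model $(1,6)$. By Proposition~\ref{prop:split} and Lemma~\ref{lem:third}, its invariants are $(24,0)$ or $(25,1)$. But both of these curves have a cusp of another model, a contradiction.

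So every eigenform with $D\ge16$ that is not split has a cusp of model $(1,3)$ or $(1,6)$. For $(25,5)$ this shows that there is exactly one curve. For $D\ge49$, Proposition~\ref{prop:split} and Lemma~\ref{lem:third} now show that all eigenforms are split. Some $R_i$ exists, and Proposition~\ref{prop:connect} completes the proof.
\end{proof}

\end{document}
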